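\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\D{\Delta}
\def\G{\Gamma}
\def\s{\sigma}
\def\e{\varepsilon}
\let\sm=\smallsetminus
\let\la=\langle
\let\ra=\rangle
\newcommand{\ncl}[1]{\la\!\la #1\ra\!\ra}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Sections of elliptic Lefschetz fibrations]
{Undecidability of the classification of elliptic Lefschetz fibrations with sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lefschetz fibrations, elliptic surfaces, monodromy factorizations, Hurwitz equivalence, undecidability}

\begin{abstract}
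An elliptic Lefschetz fibration over $S^2$ is determined by the number of its singular fibres. We show that no effective classification is possible once disjoint sections are added to the data. Namely, on one fixed elliptic surface $E(n)$, no algorithm decides whether two systems of $25$ disjoint sections are isomorphic, even if the corresponding sections are isotopic one by one. So the Hurwitz problem for monodromy factorizations is undecidable already for a torus with marked points.

We also show that every finitely presented group embeds in the fundamental group of the complement of $25$ disjoint sections of some elliptic Lefschetz fibration, and that $E(4)$ carries infinitely many non-isomorphic, non-holomorphic systems of $16$ disjoint sections.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}
By a theorem of Moishezon and Livn\'e \cite{M}, an elliptic Lefschetz fibration (LF) $f\colon X\to S^2$ has $12n$ singular fibres, and $n$ determines it up to isomorphism. It is said to be of type $E(n)$. The next question is how to classify such fibrations together with a system of $d$ disjoint sections or, equivalently, how to classify monodromy factorizations in the pure mapping class group of a torus with $d$ marked points.

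For $n=1$ the answer is known. Factorizations with $d\le9$ were written down by Korkmaz and Ozbagci \cite{KO}, and the holomorphic ones were classified by Hamada and Hayano \cite{HH}. Bhupal and Finashin \cite{BF} proved that there are no others: a system of disjoint sections of $E(1)$ is isotopic to a holomorphic one, it is determined up to isotopy by its homology classes, and for each $d$ there are at most two isomorphism classes. They formulate the classification problem for an arbitrary elliptic LF, and one may hope for an equally simple list of isomorphism classes for all $n$. Our main result says that in general there is no effective answer at all (see Section~\ref{conventions} for the terminology).

\begin{Thm}\label{undecidable}
There exist an elliptic LF $f\colon X\to S^2$, a system $S$ of $25$ disjoint sections of $f$, and a computable sequence $S^0,S^1,S^2,\dots$ of such systems with the following properties.
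\begin{enumerate}
\item For all $k$ and $i$, the section $S^k_i$ is isotopic to $S_i$ through sections.
\item No algorithm decides, given $k$, whether $S^k$ is isomorphic to $S$.
\end{enumerate}
Neither is there an algorithm deciding whether the pairs $(X,S^k)$ and $(X,S)$ are diffeomorphic, whether they are homeomorphic, or whether $X\sm S^k$ is simply connected.
\end{Thm}

\begin{Cor}\label{hurwitz}
For some $n$, Hurwitz equivalence is undecidable for factorizations of the identity into $12n$ right-handed non-separating Dehn twists in the pure mapping class group of a torus with $25$ marked points. This holds whether or not simultaneous conjugation is allowed.
\end{Cor}

The question whether the Hurwitz problem for monodromy factorizations is decidable was raised by Auroux \cite{A2}. Liberman and Teicher \cite{LT} proved undecidability for tuples of arbitrary braids. In our setting all the factors must be right-handed Dehn twists, their product must be trivial, and the genus of the fibre cannot be raised to make room for additional curves.

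\subsection{Realization and infiniteness theorems}
The invariant behind Theorem~\ref{undecidable} is the fundamental group of the complement of the sections. Although $X$ is simply connected, this group can be arbitrarily complicated. Consider the triangle group
\[
\D_5=\la \gamma_0,\gamma_1,\gamma_2\mid \gamma_0^5=\gamma_1^5=\gamma_2^5=\gamma_0\gamma_1\gamma_2=1\ra .
\]

\begin{Thm}\label{groups}
Let $H$ be a finitely presented quotient of $\D_5$. For every sufficiently large $n$ divisible by $5$, an LF $X$ of type $E(n)$ has a system $S$ of $25$ disjoint sections with $\pi_1(X\sm S)\cong H$. Every finitely presented group is a subgroup of such a group $H$.
\end{Thm}

Finiteness and holomorphicity fail on a much smaller surface.

\begin{Thm}\label{infinite}
An LF of type $E(4)$ has infinitely many systems of $16$ disjoint sections whose complements have pairwise non-isomorphic fundamental groups, and whose $i$th sections are isotopic to each other for each $i$. Only finitely many of these systems are holomorphic.
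\end{Thm}

For fibres of genus at least two, fibrations with infinitely many non-isomorphic sections were found by Lee and Serv\'an \cite{LSe}.

\subsection{The scheme of the proofs}
All our examples are twisted fibre sums of Lefschetz perturbations of Shioda's modular surfaces of levels $4$ and $5$ \cite{Sh}, taken with their torsion sections. In Section~\ref{modular} we map the fundamental groups of the complements of these sections to triangle groups. For level $5$ the existence of such a map is suggested by Livn\'e's ball quotient \cite{Li} and its relation to Hirzebruch's surfaces \cite{I}; we give a direct elementary construction.

In Section~\ref{relations} we show that one more summand can impose any given relation. Changing fundamental groups by twisted fibre sums is a familiar method in higher genus, see \cite{ABKP,OS,K}.

This does not yet give Theorem~\ref{undecidable}, for which we must also prove that certain factorizations \emph{are} equivalent. So we need a single monodromy group which contains infinitely many prescribed mapping classes, while its vanishing cycles do not kill the fundamental group. In Section~\ref{commuting} we obtain it from a version of Mihailova's fibre product of free groups \cite{Mi}. The key point is a lantern relation, which shows that commutators of the diagonal generators of this fibre product are products of twists about admissible vanishing cycles.

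\subsection{Conventions and terminology}\label{conventions}
Lefschetz fibrations are relatively minimal, have at least one singular fibre, and have one node in each singular fibre. A \emph{system of sections} is an ordered tuple $S=(S_1,\dots,S_d)$ of pairwise disjoint smooth sections, and we write $S$ also for their union. Systems $S$ and $S'$ in LFs $f\colon X\to S^2$ and $f'\colon X'\to S^2$ are \emph{isomorphic} if there are orientation-preserving diffeomorphisms $\Phi\colon X\to X'$ and $\phi\colon S^2\to S^2$ with $f'\circ\Phi=\phi\circ f$ and $\Phi(S_i)=S'_i$. A system is \emph{holomorphic} if it is isomorphic to a system of holomorphic sections of a holomorphic LF.

We put $\T=\R^2/\Z^2$. For a finite non-empty set $Q\subset\T$, we denote by $\Mod(\T,Q)$ the mapping class group which may permute the points of $Q$, and by $\PMod(\T,Q)$ its pure subgroup. The right-handed Dehn twist about a curve $c$ is $t_c$. We write $[g,h]=ghg^{-1}h^{-1}$ and use $\ncl{\ }$ for normal closures. A sequence of systems is \emph{computable} if an algorithm lists their monodromy factorizations, with the factors written as words in fixed generators of $\Mod(\T,Q)$.

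\section{Preliminaries}

\subsection{Monodromy factorizations}
By a \emph{factorization} we mean a sequence $W=(t_{c_1},\dots,t_{c_\ell})$ of twists about non-separating curves $c_j\subset\T\sm Q$ whose product is $1\in\PMod(\T,Q)$. It defines an elliptic LF of type $E(n)$, where $\ell=12n$, with a system of sections passing through $Q$. Two factorizations define isomorphic systems if and only if they are related by Hurwitz moves and a conjugation, see \cite{BH} or \cite[Sec.~2]{BF}. We write $W\sim W'$ if Hurwitz moves alone suffice.

For $g\in\Mod(\T,Q)$, not necessarily pure, $W^g=(t_{g(c_1)},\dots,t_{g(c_\ell)})$ is again a factorization. So is the concatenation $UW$ of two factorizations, and $UW^g$ describes the fibre sum twisted by $g$. We denote by $\G(W)\subset\PMod(\T,Q)$ the \emph{monodromy group}, generated by the factors of $W$. The following observation is taken from Auroux \cite{A1}.

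\begin{Lem}\label{auroux}
If $g\in\G(U)$, then $UW^g\sim UW$.
\end{Lem}

\begin{proof}
Let $t$ be a factor of $U$ and let $h$ be any mapping class. Hurwitz moves carry $t$ across the block $W^h$ in two ways. One conjugates the block by $t$ and keeps $t$. The other keeps the block and conjugates $t$ by the product of the block, which is trivial. Using the second way we bring the block next to $t$, using both we replace it by $W^{th}$ or $W^{t^{-1}h}$, and then we bring it back. Now use induction on the length of $g$.
\end{proof}

\subsection{The complement of the sections}
Let $F=\pi_1(\T\sm Q)$. The group $\Mod(\T,Q)$ acts on $F$ by outer automorphisms, so it acts on the set of normal subgroups of $F$. For $W$ as above, put
\[
N(W)=\ncl{c_1,\dots,c_\ell}\subset F,\qquad \Pi(W)=F/N(W).
\]
Then $N(W^g)=g(N(W))$ and $N(UW)=N(U)N(W)$. A twist $t_c$ acts trivially on $F/\ncl{c}$, so it preserves every normal subgroup containing $c$. In particular, $\G(W)$ preserves $N(W)$.

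\begin{Lem}\label{pi1}
Let $(X,S)$ be defined by a factorization $W$ of length $12n$, and let $\mu\in F$ be a meridian of the first marked point $q_1$. Then
\[
\pi_1(X\sm S)\cong\Pi(W)/\ncl{\mu^n}.
\]
\end{Lem}

\begin{proof}
Split $S^2$ into two discs $D$ and $D'$, with all the critical values in $D$. Up to homotopy, $f^{-1}(D)\sm S$ is $\T\sm Q$ with $2$-cells attached along the vanishing cycles, so its fundamental group is $\Pi(W)$. Attaching $f^{-1}(D')\sm S=D'\times(\T\sm Q)$ kills one more loop, $\partial D'\times\{p\}$. Take $p$ close to $q_1$. Then this loop lies in the normal circle bundle of $S_1$, whose Euler number is $-n$, and it is a section over $\partial D'$ which extends over $D'$. So, over $D$, it is homotopic to $\mu^{\pm n}$.
\end{proof}

\subsection{Isotopy of individual sections}

\begin{Lem}\label{isotopic}
If $g\in\PMod(\T,Q)$ acts trivially on $H_1(\T\sm Q)$, then the system defined by $UW^g$ can be realized in the fibration defined by $UW$, so that the corresponding sections of the two systems are isotopic through sections.
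\end{Lem}

\begin{proof}
As $g$ acts trivially on $H_1(\T)$, there is an isotopy $g_s$ of $\T$ from the identity to $g$ which fixes $q_1$. If $\lambda_i$ is a path from $q_1$ to $q_i\in Q$, then the loop $s\mapsto g_s(q_i)$ is homologous to $g(\lambda_i)-\lambda_i$. This class vanishes, since $g$ acts trivially on $H_1(\T,Q)\cong H^1(\T\sm Q)$, and $H_1(\T)$ injects into $H_1(\T,Q)$. So the loop is contractible in $\T$.

Inserting $g_s$ over the neck $S^1\times[0,1]$ of the fibre sum identifies the twisted sum with the untwisted one. The $i$th section changes only over the neck, where the constant $q_i$ is replaced by $(z,s)\mapsto g_s(q_i)$. A contraction of the loop gives the required isotopy.
\end{proof}

\section{Monodromy factorizations of $E(2)$ and $E(5)$ with $16$ and $25$ sections}\label{modular}

\subsection{The modular factorizations}
Let $m=4$ or $5$, and let $Q\subset\T$ be the subgroup of the $m^2$ points of order dividing $m$. By a \emph{straight circle} we mean a simple closed geodesic of $\T$ which misses $Q$. For each rational direction, $Q$ lies on $m$ parallel closed geodesics, so the straight circles of this direction fall into $m$ isotopy classes.

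The congruence subgroup $\G_m=\ker(\SL_2(\Z)\to\SL_2(\Z/m))$ acts linearly on $\T$ and fixes $Q$ pointwise, which gives a homomorphism $\G_m\to\PMod(\T,Q)$. It is classical that $\G_m$ acts freely on the upper half-plane, and that the quotient is a sphere with $\kappa=6$ punctures for $m=4$ and $\kappa=12$ punctures for $m=5$. Loops around the punctures give generators $P_1,\dots,P_\kappa$ of $\G_m$ with $P_1\cdots P_\kappa=1$. Their invariant directions represent all the $\G_m$-orbits of rational directions. Each $P_j$ is conjugate in $\SL_2(\Z)$ to the shear $(x,y)\mapsto(x\pm my,y)$, with a common sign which we are free to choose.

This shear fixes the $m$ circles $y\in\frac1m\Z$ pointwise and is a Dehn twist on each annulus between them. So, for the appropriate sign, $P_j$ is the product of the right-handed twists about $m$ parallel straight circles, one in each isotopy class. The relation $P_1\cdots P_\kappa=1$ becomes a factorization, which we denote by $V_m$. It has length $24$ for $m=4$ and $60$ for $m=5$.

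\begin{Lem}\label{straight}
For every straight circle $c$ we have $t_c\in\G(V_m)$ and $c\in N(V_m)$.
\end{Lem}

\begin{proof}
Some element of $\G_m$ sends $c$ to a circle isotopic to a vanishing cycle of $V_m$, and the image of $\G_m$ is contained in $\G(V_m)$.
\end{proof}

We will use in particular the straight circles
\[
a=\{y=\tfrac1{2m}\},\qquad b=\{x=\tfrac1{2m}\}.
\]

\subsection{Homomorphisms to triangle groups}
Let $C\subset Q$ be the subgroup generated by $(0,\frac1m)$, and consider the branched covering
\[
\pi\colon\T\to\T/C\to(\T/C)/\pm1=:P
\]
of the $2$-sphere $P$. For both values of $m$, the set $\pi(Q)$ consists of three points $o_j=\pi(\frac jm,0)$, $j=0,1,2$, and $\pi^{-1}(\pi(Q))=Q$. Let $\gamma_j$ be standard loops around the $o_j$, so that $\gamma_0\gamma_1\gamma_2=1$. Then $\D_5$ is a quotient of $\pi_1(P\sm\pi(Q))$, and so is the Euclidean triangle group
\[
\D_4=\la \gamma_0,\gamma_1,\gamma_2\mid \gamma_0^4=\gamma_1^2=\gamma_2^4=\gamma_0\gamma_1\gamma_2=1\ra .
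\]
Denote by $\psi\colon F\to\D_m$ the homomorphism induced by $\pi$.

\begin{Prop}\label{triangle}
$N(V_m)\subset\ker\psi$.
\end{Prop}

\begin{proof}
Let $c$ be a straight circle, let $c_0\subset\T$ be the parallel circle subgroup, and put $k=|C\cap c_0|$. Then $c$ covers its image $c'\subset\T/C$ with degree $k$. After a small translation of $c$, the circles $c'$ and $-c'$ are disjoint. So $\pi$ maps $c$ with degree $k$ onto a simple closed curve $c''\subset P\sm\pi(Q)$. A simple closed curve in a thrice-punctured sphere is either contractible or parallel to a puncture. Hence $\psi(c)$ is trivial or conjugate to some $\gamma_j^{\pm k}$, where $c''$ separates $o_j$ from the other two points. If $k=m$, we are done.

The connected set $\pi(c_0)$ is disjoint from $c''$. Indeed, otherwise $c$ would be a translate of $c_0$ by a point of $C$, and would meet $Q$. The group $Q\cap c_0$ has order $m$, so its image in $Q/C\cong\Z/m$ has index $k$. If $k=1$, then $\pi(c_0)$ contains all three points $o_j$, and $c''$ is contractible. The only remaining case is $m=4$, $k=2$. Then $\pi(c_0)$ contains $o_0$ and $o_2$, so $\psi(c)$ is trivial or conjugate to $\gamma_1^{\pm2}=1$.
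\end{proof}

\begin{Lem}\label{image}
For $m=5$ the homomorphism $\psi$ is onto. For $m=4$ its image has finite index in $\D_4$ and is generated by the images of meridians, which are half-turns of the Euclidean plane.
\end{Lem}

\begin{proof}
For $m=5$, a thin disc neighbourhood of the segment $[\frac15,\frac25]\times\{0\}$ is mapped by $\pi$ homeomorphically onto a disc which contains $o_1$ and $o_2$, but not $o_0$. The loops in this disc generate $\pi_1(P\sm\pi(Q))$.

For $m=4$, the index is finite because $\pi$ is a finite branched covering. The group $F$ is generated by meridians together with loops freely homotopic to $a$ and $b$, and the latter lie in $\ker\psi$. Since $\pi$ has local degree $2$ over $o_0$ and $o_2$, and $1$ over $o_1$, the meridians are sent to conjugates of $\gamma_0^2$, $\gamma_1$ and $\gamma_2^2$. These have order $2$.
\end{proof}

\section{Imposing relations by fibre sums}\label{relations}

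\subsection{Pinching a vanishing cycle}\label{pinch}
Collapsing $a$ to a point turns $\T$ into a sphere $\widehat\T$ with two points $p_+$ and $p_-$ identified; they correspond to the upper and the lower side of $a$. We use the node as the basepoint, and orient $b$ from $p_+$ to $p_-$. Then
\[
\bar F:=F/\ncl{a}=F_+*\la b\ra,\qquad F_+=\pi_1(\widehat\T\sm Q,p_+).
\]
Loops in $\widehat\T\sm Q$ based at $p_-$ also represent elements of $\bar F$. For $u\in F_+$ define an automorphism $\theta_u$ of $\bar F$ by
\[
\theta_u(b)=ub,\qquad \theta_u(x)=uxu^{-1}\quad\text{for }x\in F_+.
\]
Clearly $\theta_u\theta_v=\theta_{uv}$, and $\theta_u$ induces the identity on $\bar F/\ncl{u}$.

Let $\alpha\subset\T$ be an embedded arc from the upper side of $a$ to a point $q\in Q$, with interior disjoint from $a\cup Q$. Denote by $x_\alpha\in F_+$ the positive meridian of $q$ reached along $\alpha$, and by $e_\alpha$ the upper boundary component of a regular neighbourhood of $a\cup\alpha$. We use the analogous notation for arcs starting from the lower side of $a$.

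In $\widehat\T$ the curve $e_\alpha$ bounds a disc containing just $p_+$ and $q$. The twist about it gives one extra turn around $q$ to any path which starts from $p_+$ and leaves this disc. Hence
\begin{equation}\label{push}
t_{e_\alpha}^{\e}\ \text{ induces }\ \theta_{x_\alpha}\ \text{ on }\ \bar F,
\end{equation}
where the sign $\e=\pm1$ depends only on the orientation conventions.

The elements $x_\alpha$ generate $F_+$. Writing $u\in F_+$ as a word in them, and replacing each $x_\alpha$ by $t_{e_\alpha}^\e$, we obtain a pure mapping class which induces $\theta_u$. We call it a \emph{push along $u$}. The curves $e_\alpha$ have zero algebraic intersection numbers, so their twists commute on $H_1(\T\sm Q)$. Thus, a push defined by a word in the commutator subgroup satisfies the assumption of Lemma~\ref{isotopic}.

\subsection{One summand for one relation}

\begin{Prop}\label{one-relation}
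Let $U$ be a factorization with $N(U)\supset N(V_m)$, and let $g$ be a push along $u\in F_+$. Then $\Pi(UV_m^g)=\Pi(U)/\ncl{u}$.
\end{Prop}

\begin{proof}
By Lemma~\ref{straight}, $N(V_m)$ contains $a$ and $b$, so we may work in $\bar F$. There $N(V_m^g)=\theta_u(N(V_m))$. This subgroup is contained in $N(V_m)\ncl{u}$, and it contains $\theta_u(b)=ub$. Therefore $N(U)N(V_m^g)=N(U)\ncl{u}$.
\end{proof}

\begin{Cor}\label{all-quotients}
Let $N\supset N(V_m)$ be a normal subgroup of $F$ such that $F/N$ is finitely presented. Then $N=N(U)$ for some concatenation $U$ of conjugates of $V_m$.
\end{Cor}

\begin{proof}
The subgroup $N/N(V_m)\subset\Pi(V_m)$ is the normal closure of finitely many elements. They can be represented in $F_+$, since $b\in N(V_m)$. Start with $V_m$ and apply Proposition~\ref{one-relation} once for each of them.
\end{proof}

\section{Fibre products in monodromy groups}\label{commuting}

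In this section $m=5$, and $\psi$ is viewed as a homomorphism $\bar F\to\D_5$.

\subsection{Two arcs with matching meridians}

\begin{Lem}\label{arcs}
There are disjoint embedded arcs $s_1,s_2\subset\T$, each meeting $Q$ exactly in its endpoints and crossing $a$ once, whose upper halves $\alpha_i$ and lower halves $\alpha'_i$ satisfy the following conditions:
\begin{enumerate}
\item $\psi(x_{\alpha_i})=\psi(x_{\alpha'_i})$ for $i=1,2$;
\item $\psi(x_{\alpha_1})$ and $\psi(x_{\alpha_2})$ generate $\D_5$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $D_-$ be the disc from the proof of Lemma~\ref{image}, and let $D_+$ be its translate by $(0,\frac15)\in C$. In $\widehat\T$, enlarge $D_\pm$ by a thin vertical finger so that it contains $p_\pm$. The discs remain disjoint, and $\psi$ maps each of the groups $\pi_1(D_\pm\sm Q,p_\pm)$ onto $\D_5$. The translation identifies the two groups up to a choice of base path. As $\pi$ is $C$-invariant, the two restrictions of $\psi$ then differ by a conjugation in $\D_5$.

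Join $p_+$ to the two marked points of $D_+$ by arcs $\alpha_1,\alpha_2\subset D_+$ meeting only at $p_+$. They satisfy (2). For the corresponding arcs $\alpha'_1,\alpha'_2\subset D_-$, condition (1) holds up to a simultaneous conjugation. Dragging $p_-$ along a loop in $D_-\sm Q$ changes these arcs so that both $x_{\alpha'_i}$ are conjugated by that loop. Since such loops realize all the elements of $\D_5$, we can achieve (1) exactly. Finally, we return to $\T$ and slide the ends of the $\alpha'_i$ along $a$ until they match those of the $\alpha_i$. This is possible because any ordered pair of distinct points of a circle can be moved to any other one by an isotopy.
\end{proof}

Let $E$ be the free group on $x_1,x_2$. It maps to $F_+$ by $x_i\mapsto x_{\alpha_i}$, and then by $\psi$ onto $\D_5$. Put $e_i=e_{\alpha_i}$ and $e'_i=e_{\alpha'_i}$, and define homomorphisms $\varphi,\varphi'\colon E\to\PMod(\T,Q)$ by
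\[
\varphi(x_i)=t_{e_i}^\e,\qquad \varphi'(x_i)=t_{e'_i}^\e .
\]
By \eqref{push}, $\varphi(u)$ is a push along the image of $u$ in $F_+$. The curves $e_1,e_2$ are disjoint from $e'_1,e'_2$, so the images of $\varphi$ and $\varphi'$ commute. Hence the \emph{diagonal} $\rho(u)=\varphi(u)\varphi'(u)$ is a homomorphism as well, and
\begin{equation}\label{conj}
\rho(u)\varphi(v)\rho(u)^{-1}=\varphi(uvu^{-1})\qquad\text{for }u,v\in E.
\end{equation}

\subsection{Commutators in the diagonal}
Fix a finitely presented quotient $H$ of $\D_5$, and let $N=\ker(F\to H)$. Consider the group
\[
\mathcal G=\{h\in\Mod(\T,Q)\mid h(N)=N\}.
\]
It contains $t_a$, since $a\in N$. Let $\mathcal T$ be the normal closure of $t_a$ in $\mathcal G$.

\begin{Lem}\label{available}
For every finite subset of $\mathcal T$ there is a concatenation $U$ of conjugates of $V_5$ such that $N(U)=N$ and $\G(U)$ contains this subset.
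\end{Lem}

\begin{proof}
The subset lies in a subgroup generated by finitely many twists $h_jt_ah_j^{-1}$ with $h_j\in\mathcal G$. By Lemma~\ref{straight}, $h_jt_ah_j^{-1}\in\G(V_5^{h_j})$. By Proposition~\ref{triangle}, $N(V_5^{h_j})\subset h_j(N)=N$. So it is enough to append the $V_5^{h_j}$ to the factorization given by Corollary~\ref{all-quotients}.
\end{proof}

\begin{Lem}\label{lantern}
$\rho([E,E])\subset\mathcal T$.
\end{Lem}

\begin{proof}
Let $\s_i$ be the right-handed half-twist along $s_i$. It is supported in a disc containing two marked points, and it acts on their standard meridians, suitably ordered, by $(\mu,\mu')\mapsto(\mu\mu'\mu^{-1},\mu)$. Take the basepoint at an intersection of $a$ with the boundary of this disc. Then the images of the two meridians in $\bar F$ are $x_{\alpha_i}$ and $x_{\alpha'_i}$, so $\psi(\mu)=\psi(\mu')$ by Lemma~\ref{arcs}. It follows that $\s_i$ preserves $\psi$, and so $\s_i\in\mathcal G$.

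A regular neighbourhood of $a\cup s_i$ is an annulus with two marked points, bounded by $e_i$ and $e'_i$. The lantern relation in this annulus reads
\[
t_{e_i}t_{e'_i}=t_a\,t_{\s_i(a)}\,\s_i^2=(t_a\s_i)^2 .
\]
So $\rho(x_i)=(t_a\s_i)^{2\e}$ belongs to $\mathcal G$, and is congruent to $\s_i^{2\e}$ modulo $\mathcal T$. The arcs $s_1$ and $s_2$ are disjoint, so $\s_1$ and $\s_2$ commute. Thus the image of $\rho(E)$ in $\mathcal G/\mathcal T$ is abelian.
\end{proof}

\begin{Prop}\label{mihailova}
Let $\zeta_1,\dots,\zeta_p\in[E,E]$, and let $r_1,\dots,r_l\in E$ be trivial in $H$. Denote by $M\subset E$ the subgroup generated by the elements
\[
w\,[\zeta_i,r_j]\,w^{-1},\qquad w\in\la\zeta_1,\dots,\zeta_p\ra,\quad 1\le i\le p,\quad 1\le j\le l.
\]
Then there is a concatenation $U$ of conjugates of $V_5$ such that $N(U)=N$ and $\varphi(M)\subset\G(U)$.
\end{Prop}

\begin{proof}
The pushes $\varphi(r_j)^{\pm1}$ induce the identity on $\bar F/\ncl{r_j}$, of which $H$ is a quotient. Hence $\varphi(r_j)\in\mathcal G$. By Lemma~\ref{lantern}, $\rho(\zeta_i)\in\mathcal T$. Since $\mathcal T$ is normal in $\mathcal G$, formula \eqref{conj} gives
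\[
\varphi([\zeta_i,r_j])=[\rho(\zeta_i),\varphi(r_j)]\in\mathcal T .
\]
Apply Lemma~\ref{available} to the finitely many elements $\rho(\zeta_i)$ and $\varphi([\zeta_i,r_j])$. By \eqref{conj} again, the group they generate contains $\varphi(M)$.
\end{proof}

\section{Quotients of the triangle group}

\subsection{Embeddings into simple quotients}
We use two known results. First, every countable group embeds in a finitely generated simple group \cite[Theorem~IV.3.5]{LS}. Second, two finitely generated groups have a non-trivial common quotient if each of them is not virtually cyclic and is hyperbolic relative to a collection of proper subgroups \cite[Theorem~1.4]{AMO}.

\begin{Lem}\label{simple}
Every countable group $L$ embeds in an infinite simple quotient of $\D_5$.
\end{Lem}

\begin{proof}
Embed $L\times\Z$ in a finitely generated simple group $\Sigma$. The group $\Sigma*\Sigma$ is hyperbolic relative to its factors. The cocompact Fuchsian group $\D_5$ is hyperbolic relative to the trivial subgroup. So they have a non-trivial common quotient. Being finitely generated, it has a simple quotient. At least one of the two copies of $\Sigma$ maps to the latter non-trivially, and therefore injectively.
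\end{proof}

\subsection{Inseparable sets of words}
Fix disjoint recursively enumerable sets $A,B$ of non-negative integers which are \emph{recursively inseparable}, that is, no decidable set contains $A$ and is disjoint from $B$. For example, one can take the numbers of the programs which halt with output $0$, and of those which halt with output $1$. The idea of encoding such a pair in a group goes back to Miller \cite{Mil}.

\begin{Lem}\label{words}
There exist a finitely presented group $L=\la z_1,\dots,z_p\mid R_1,\dots,R_l\ra$, a word $v$ in the $z_i$ which is non-trivial in $L$, and a computable sequence of words $v_k$ in the $z_i$, such that
\begin{enumerate}
\item for $k\in A$, the word $v_k$ lies in the normal closure of the commutators $[z_i,R_j]$ in the free group on the $z_i$;
\item for $k\in B$, we have $v_k=v$ in $L$.
\end{enumerate}
\end{Lem}

\begin{proof}
In the recursively presented group
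\[
\la y,y_0,y_1,\dots\mid y_k=1\ \ (k\in A),\quad y_k=y\ \ (k\in B)\ra
\]
we have $y\ne1$, since $A\cap B=\emptyset$. The Higman--Neumann--Neumann construction embeds this group in a recursively presented group with two generators, sending $y$ and the $y_k$ to explicit words \cite[Theorem~IV.3.1]{LS}. By Higman's theorem \cite[Theorem~IV.7.1]{LS}, the latter embeds in a finitely presented group $\la z_2,\dots,z_p\mid R_1,\dots,R_l\ra$. So we can view $y$ and the $y_k$ as words in $z_2,\dots,z_p$, with $y_k$ computable from $k$.

Add a free generator $z_1$ to obtain $L$, and put $v=[z_1,y]$ and $v_k=[z_1,y_k]$. Then $v\ne1$ in $L$, and (2) is clear. For $k\in A$ the word $y_k$ lies in the normal closure of the $R_j$, which becomes central modulo the $[z_i,R_j]$. This gives (1).
\end{proof}

\section{Proof of the main Theorems}

\subsection{Proof of Theorem \ref{groups}}
By Proposition~\ref{triangle}, Lemma~\ref{image} and Corollary~\ref{all-quotients}, there is a concatenation $U$ of conjugates of $V_5$ with $N(U)=\ker(F\to H)$. We may append any number of copies of $V_5$ without changing $N(U)$, and each copy adds $5$ to $n$. Every meridian $\mu$ satisfies $\psi(\mu)^5=1$, so Lemma~\ref{pi1} gives $\pi_1(X\sm S)\cong H$.

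Now let $L=\la z_1,\dots,z_p\mid R_1,\dots,R_l\ra$ be any finitely presented group. Embed it in a quotient $H_1$ of $\D_5$ by Lemma~\ref{simple}, and lift the $z_i$ to elements $\zeta_i\in\D_5$. The embedding factors through the finitely presented group $H=\D_5/\ncl{R_1(\zeta),\dots,R_l(\zeta)}$, so $L$ embeds in $H$.
\qed

\subsection{Proof of Theorem \ref{undecidable} and Corollary \ref{hurwitz}}
Take $L$, $v$ and $v_k$ from Lemma~\ref{words}, and embed $L$ in an infinite simple quotient $H_1$ of $\D_5$. The group $E$ maps onto $H_1$, which is perfect, so the $z_i$ lift to elements $\zeta_i\in[E,E]$. Put $r_j=R_j(\zeta)\in E$.

Since $H_1$ is simple and $v\ne1$, each of $x_1,x_2$ is equal in $H_1$ to a product of conjugates of $v(\zeta)^{\pm1}$. Let $H$ be the quotient of $\D_5$ by two such relations and by the relations $r_j=1$. Then
\begin{itemize}
\item $H$ is finitely presented, and it is non-trivial because it maps onto $H_1$;
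\item $z_i\mapsto\zeta_i$ defines a homomorphism $L\to H$;
\item $H$ is the normal closure of $v(\zeta)$.
\end{itemize}
Let $M$ and $U$ be given by Proposition~\ref{mihailova} for $H$, the $\zeta_i$ and the $r_j$. Put
\[
W=UV_5,\qquad W_k=UV_5^{g_k},\quad\text{where }\ g_k=\varphi(v_k(\zeta)).
\]
All these factorizations have the same length $12n$, with $n$ divisible by $5$. The sequence $W_k$ is computable, since $U$ and the $\zeta_i$ do not depend on $k$.

Let $(X,S)$ be defined by $W$. As $v_k(\zeta)\in[E,E]$, the push $g_k$ acts trivially on $H_1(\T\sm Q)$. By Lemma~\ref{isotopic}, $W_k$ is realized by a system $S^k$ in the same fibration $X$, with $S^k_i$ isotopic to $S_i$. This proves (1).

If $k\in A$, then $v_k(\zeta)\in M$ by Lemma~\ref{words}(1), so $g_k\in\G(U)$. By Lemma~\ref{auroux}, $W_k\sim W$, and so $S^k$ is isomorphic to $S$.

If $k\in B$, then $v_k(\zeta)=v(\zeta)$ in $H$. By Proposition~\ref{one-relation},
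\[
\Pi(W_k)=H/\ncl{v(\zeta)}=1.
\]
So Lemma~\ref{pi1} shows that $X\sm S^k$ is simply connected, while $\pi_1(X\sm S)\cong H\ne1$.

Thus each of the questions in Theorem~\ref{undecidable} and Corollary~\ref{hurwitz}, applied to $W_k$ and $W$, has one answer for all $k\in A$ and the opposite answer for all $k\in B$. An algorithm answering it would separate $A$ from $B$, which is impossible.
\qed

\subsection{Proof of Theorem \ref{infinite}}
Now let $m=4$. By Lemma~\ref{image}, the infinite group $\psi(F)=\psi(F_+)$ contains two distinct half-turns. Their commutator is a non-zero translation $\tau$. Choose a commutator $u\in F_+$ with $\psi(u)=\tau$, and a push $g$ along $u$ defined by a commutator word. The factorizations
\[
V_4\,V_4^{h_j},\qquad h_j=g^{2^j},\quad j\ge0,
\]
have length $48$. By Lemma~\ref{isotopic}, they define systems $S^j$ in one LF $X$ of type $E(4)$, whose corresponding sections are isotopic. By Proposition~\ref{one-relation} and Lemma~\ref{pi1},
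\[
G_j:=\pi_1(X\sm S^j)\cong\Pi(V_4)/\ncl{\mu^4,\,u^{2^j}}.
\]

Let $j<j'$, and let $\Lambda\subset\D_4$ be the lattice of translations. For a suitable $s$, the element $\tau$ has order exactly $2^{j'}$ in the finite group $K=\D_4/2^s\Lambda$. As $G_j$ is a quotient of $G_{j'}$, the finite set $\operatorname{Hom}(G_j,K)$ is contained in $\operatorname{Hom}(G_{j'},K)$. The inclusion is strict, because the homomorphism induced by $\psi$ belongs only to the second set. So $G_j\not\cong G_{j'}$.

It remains to see that for fixed $n$ and $d$ there are finitely many isomorphism classes of holomorphic systems. Take $S_1$ as the zero section. All the fibres are irreducible, so the fibration coincides with its Weierstrass model $y^2=x^3+p(t)x+q(t)$, where $\deg p\le4n$ and $\deg q\le6n$. A holomorphic section disjoint from $S_1$ is a solution in polynomials $x(t)$, $y(t)$ of degrees at most $2n$ and $3n$. So the holomorphic systems are parametrized by a constructible subset of an affine space. It has finitely many path components, and the isomorphism class is constant on each of them.
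\qed

\section{Concluding remarks}

\subsection{Lifts of a standard factorization}
The factorizations $W$ and $W_k$ have the same image in $\SL_2(\Z)$. By \cite{M}, one and the same sequence of Hurwitz moves turns all of them into lifts of $(t_a^3t_b)^{3n}$. For $n=1$, this is the factorization whose lifts are listed in \cite{BF}. Note also that the number of Hurwitz moves needed to pass from $W_k$ to $W$, when this is possible, is not bounded by any computable function of $k$.

\subsection{A configuration which is not algebraic}
By Lemma~\ref{image}, for $m=4$ the group $\psi(F)$ is $\Z^2\rtimes\Z/2$, with $\Z/2$ acting by $-1$. It maps onto the infinite dihedral group, with all the meridians going to reflections. By Corollary~\ref{all-quotients} and Lemma~\ref{pi1}, this dihedral group is $\pi_1(X\sm S)$ for some system of $16$ sections. The double covering of $X$ branched along $S$ then has first Betti number $1$. So $(X,S)$ is not diffeomorphic to a projective surface with a union of algebraic curves, whatever singular fibres one allows.

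\subsection{Fewer sections}
We have not determined how many sections are needed for these phenomena. For $d=1$ the classification is that of \cite{M}. For $d=2$, the group $\PMod(\T,Q)$ is the braid group $B_4$ modulo its centre, and our factorizations are the factorizations of the $n$th power of the full twist into half-twists. They form a single Hurwitz orbit by \cite[Theorem~18.1]{LLS}. So the least $d$ for which some $E(n)$ has infinitely many isomorphism classes of systems lies between $3$ and $16$, and the least $d$ for which the isomorphism problem is undecidable lies between $3$ and $25$.

\end{document}
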